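\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ol}{\overline}
\newcommand{\set}{\,|\,}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\vol}{\operatorname{vol}}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}
\title{Degenerations and boundedness of twistor spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We investigate the limits of the twistor spaces associated to arbitrary non-collapsing sequences of compact self-dual 4-manifolds with bounded Betti numbers. We prove the following 3 results.
(a) After passing to a subsequence, the twistor spaces are fibers of one proper flat holomorphic family, whose central fiber is the Donaldson--Friedman space made from the limit and its bubbles.
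(b) Finitely many such families contain all twistor spaces satisfying given bounds. In particular, self-dual manifolds with bounded Betti numbers and Yamabe constant at least $c>0$ fall into finitely many deformation classes.
(c) If the limit is unobstructed, all self-dual structures near it belong to one connected family with smooth base.
No symmetry, algebraicity or unobstructedness is assumed in (a) and (b).
\end{abstract}
\maketitle

\section{Introduction.}

A metric on an oriented 4-manifold $M$ is {\em self-dual}\, if the half $W_-$ of its Weyl tensor is zero. This condition is conformally invariant. By Penrose and Atiyah, Hitchin and Singer \cite{AHS}, it is the integrability condition for a natural almost complex structure on a 2-sphere bundle $Z\to M$, the {\em twistor space}. The antipodal map of the fibers is an anti-holomorphic involution $\sigma$, called the real structure, and the fibers are real rational curves with normal bundle $\mathscr O(1)^{\oplus2}$. Conversely, such a fibration of a complex 3-fold determines a self-dual conformal structure.

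Many twistor spaces are obtained by smoothing singular spaces. Donaldson and Friedman \cite{DF} blow up a twistor line in each of two twistor spaces, identify the exceptional quadrics, and deform the resulting normal crossing space into a twistor space of the connected sum. LeBrun and Singer \cite{LS} carried this over to orbifolds with $\mathbb Z_2$-singularities, and analytic gluing theorems were proved in \cite{Fl,KS,AV}.

In the opposite direction, Tian and Viaclovsky \cite{TV1,TV2,TV3} proved that a non-collapsing sequence of self-dual metrics of constant scalar curvature subconverges to a union of orbifolds (see also Anderson \cite{An}). Chang, Qing and Yang \cite{CQY} arranged the bubbles into a tree and obtained a finiteness theorem for diffeomorphism types. These results concern the metrics. Honda \cite{Ho} asked what becomes of the twistor spaces in such a limit, and gave explicit answers for three degenerations of the LeBrun metrics \cite{LB} on $n\CP^2$. His method uses projective models. A general twistor space has no such model, and may have no non-constant meromorphic function.

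The purpose of this paper is to answer the question for all non-collapsing sequences. We show that {\em every non-collapsing degeneration of self-dual manifolds with bounded Betti numbers is of Donaldson--Friedman type}. That is, along a subsequence the twistor spaces are fibers of a single proper flat holomorphic family, whose central fiber is glued from the blown-up twistor spaces of the limit and of the bubbles (Theorem \ref{thm:main}). We then show that finitely many of these families suffice (Theorem \ref{thm:bdd}). In particular, {\em for any $n$ and $c>0$, the compact self-dual manifolds with $b_1+b_2\le n$ and Yamabe constant at least $c$ form only finitely many deformation classes} (Theorem \ref{thm:Y}).

This finiteness does not follow from compactness and gluing alone. Kovalev and Singer \cite{KS} describe, for each large neck length $T$, the solutions near a glued metric as the zeros of a finite-dimensional obstruction map. But one has to exclude that infinitely many components of these zero sets appear as $T\to\infty$. The main point of this paper is that the equations can be chosen {\em holomorphic in $e^{-T}$, including at $e^{-T}=0$}.

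In Section 2 we start from the theorem of Tian and Viaclovsky and decompose the manifolds into converging pieces and necks, on which the conformal structures approach a cylinder exponentially. The arguments there adapt the bubble analysis of \cite{AC,Ba,CQY} and the Chern--Simons proof of decay for instantons \cite{Don}.

In Section 3 we construct holomorphic coordinates which are valid along the entire length of a neck. In these coordinates the twistor space is exactly a hypersurface $xy=t$, and the limit is a Donaldson--Friedman space.

In Section 4 we construct a finite-dimensional family which contains every twistor space near a given limit. Here we borrow from Douady \cite{Dou} and Grauert \cite{Gr} the idea of using compactness of restriction maps to cut a space of transition functions down to finite dimension. The usual statement of versality does not suffice, because we are given only a sequence of spaces and not a family.

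Section 5 contains the theorems quoted above. In the final section we discuss the non-collapsing hypothesis.

\section{Degenerations of self-dual metrics to nodal spaces}

\subsection{Nodal self-dual spaces}
Let $X$ be an oriented 4-manifold, possibly disconnected, which consists of a compact part and finitely many ends grouped in pairs. We index the pairs by a set $E$. The two ends belonging to $e\in E$ are identified, with opposite orientations, with $[0,\infty)\times S^3/\Gamma_e$, where $\Gamma_e\subset{\rm SO}(4)$ is a finite group acting freely on $S^3$. We write $u$ for the first coordinate. We fix a reference metric $g_0$ which equals $du^2+g_{S^3}$ on the ends, and use it to define all norms.

For $T=(T_e)_{e\in E}$ with all $T_e$ large, let $X(T)$ be the closed manifold obtained by replacing each pair of ends with a neck $[0,T_e]\times S^3/\Gamma_e$. We assume that $X(T)$ is connected. Put $\ell=\min(u,T_e-u)$ on the necks and $\ell=0$ elsewhere, and
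$$
\|h\|_{k,\delta}=\sum_{j\le k}\sup e^{\delta\ell}|\nabla^jh|.
$$
On $X$ we use the same norms with $\ell=u$.

A {\em nodal self-dual space}\, is such an $X$, together with a number $\delta\in(0,1/2)$ and a self-dual metric $g$ satisfying $\nabla^k(g-g_0)=O(e^{-2\delta u})$ for all $k$. By interpolating between the two ends on $|u-T_e/2|\le1$ with a fixed cut-off function $\chi$, we obtain a metric $g_T$ on $X(T)$. We say that compact self-dual manifolds $(M_i,[g_i])$ {\em converge to $X$}\, if there are $T_i$ with all $T_{i,e}\to\infty$, oriented diffeomorphisms $M_i\simeq X(T_i)$, and representatives $g_i$ such that
\begin{equation}\label{conv}
\|g_i-g_{T_i}\|_{k,\delta}\to0\quad\text{for every }k.
\end{equation}
If $E$ is empty, this is smooth convergence.

\subsection{The theorem of Tian and Viaclovsky}
Let $\mathscr M(n,K)$ be the set of compact connected self-dual conformal manifolds with $b_1+b_2\le n$ which have a representative of volume one and constant scalar curvature $s$, such that $|s|\le K$ and
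\begin{equation}\label{sob}
\|f\|_{L^4}\le K\|df\|_{L^2}+\|f\|_{L^2}
\end{equation}
for all functions $f$. This is our meaning of {\em non-collapsing}. Yamabe minimizers show that the self-dual manifolds with $b_1+b_2\le n$ and Yamabe constant $Y\ge c>0$ belong to $\mathscr M(n,K)$, with $K$ depending only on $c$ \cite[Section 3]{TV2}.

We call $\mathcal E(D)=\int_D|\Rm|^2$ the energy of a subset $D$. For a self-dual metric the Chern--Weil form $\omega=p_1(\Lambda_+)+2p_1(\Lambda_-)$ is given by
\begin{equation}\label{omega}
4\pi^2\omega=\Big(2|W_+|^2+\frac12|{\rm Ric}_0|^2-\frac{s^2}{24}\Big)dV.
\end{equation}
Hence the total energy is bounded on $\mathscr M(n,K)$. For the above representatives we use the following results (\cite[Theorem 3.1]{TV1}, \cite[Theorem 1.1 and Section 7]{TV2}).

\begin{enumerate}
\item[(A)] There are positive constants $r_0,\epsilon_0,v_0,C_k$ such that $\vol B_r(p)\ge v_0r^4$ for $r\le r_0$. If moreover $\mathcal E(B_r(p))\le\epsilon_0$, then $|\nabla^k\Rm|\le C_kr^{-2-k}\mathcal E(B_r(p))^{1/2}$ on $B_{r/2}(p)$.
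\item[(B)] If $0<\lambda_i\le r_0$, any sequence $(M_i,\lambda_i^{-2}g_i,p_i)$ subconverges in the pointed Gromov--Hausdorff sense, and smoothly outside a finite set. The limit is a finite union of complete orbifolds with finitely many singular points, glued at finitely many points. Its non-compact ends are finite in number and ALE.
\end{enumerate}

\subsection{Pieces and necks}
Take a sequence $(M_i,g_i)$ of such representatives, and define on $M_i$
$$
\rho(p)=\sup\{r\le r_0\set\mathcal E(B_r(p))\le\epsilon_0\}.
$$
This function is positive and 1-Lipschitz. If $\rho(p)<r_0$, the ball $B_{\rho(p)}(p)$ has energy $\epsilon_0$. Let $d_i$ be the distance defined by $\rho^{-2}g_i$.

Given $p_i\in M_i$, apply (B) with $\lambda_i=\rho(p_i)$. The functions $\rho/\lambda_i$ subconverge to a function, again written $\rho$. It has finitely many zeros by the energy bound, and by (A) the convergence of the metrics is smooth where $\rho>0$. We call the component $V$ of $\{\rho>0\}$ containing the base point the {\em piece}\, of $(p_i)$. It has finitely many {\em inner}\, ends, which are punctures, and finitely many {\em outer}\, ends, which are ALE. Each end is asymptotic to a flat cone $\R^4/\Gamma$, and $|\Gamma|$ is bounded in terms of $v_0$.

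If $r$ is the radial function of an end, then $\rho/r\to1$ along it. Indeed, the upper bound follows from the Lipschitz property. The lower bound holds because, for fixed $\theta<1$, the balls of radius $\theta r$ lie in the end and their energy tends to zero. In particular $\rho^{-2}g$ is complete on $V$. We call $V$ {\em trivial}\, if it is a flat cone $(\R^4\backslash\{0\})/\Gamma$. In that case the same reasoning gives $\rho=r$.

Two sequences $(p_i)$ and $(p'_i)$ are {\em separated}\, if $d_i(p_i,p'_i)\to\infty$. Then any compact subsets of their pieces embed disjointly in $M_i$ for large $i$.

\begin{lemma}\label{lem:pieces}
The number of mutually separated sequences with non-trivial pieces is bounded in terms of $n$ and $K$.
\end{lemma}

\begin{proof}
We may assume that $\lambda=\lim\lambda_i$ exists for each sequence. If $V$ has no outer end, we apply \eqref{sob} to cut-off functions tending to $1$ on $V$ and obtain $\lambda^4\vol V\ge1$. So there is at most one such piece. All other pieces have infinite volume, hence have $\lambda=0$, and are scalar-flat.

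Suppose that such a piece $V$ is not flat. Then $\int_V\omega>0$ by \eqref{omega}. Modulo integers, this integral is a sum of Chern--Simons invariants of flat connections on the spaces $S^3/\Gamma$, and these lie in $|\Gamma|^{-1}\mathbb Z$. Since $|\Gamma|$ is bounded, $\mathcal E(V)$ has a uniform positive lower bound. This bounds the number of non-flat pieces.

If $V$ is flat and has an outer end, its completion is $\R^4/\Gamma$ with $\Gamma$ finite. It has an inner end, since $B_{\lambda_i}(p_i)$ has energy $\epsilon_0$. So it is either trivial or has at least three ends.

Suppose there are $m$ flat pieces with at least three ends. Truncate their ends and embed them in $M_i$. Consider the graph whose vertices are these pieces and the components of their complement, and whose edges are the boundary components. It is connected and its first Betti number is at most $n$. Hence it has at least $m+2-2n$ vertices of valence one. Each of these is a component $D$ of the complement, attached to one end of one piece.

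If this end is inner, then for large $i$ the set $D$ contains a point $p$ with $2\rho(p)<\min_{\partial D}\rho$. The ball $B_{\rho(p)}(p)$ cannot meet $\partial D$, so $\mathcal E(D)\ge\epsilon_0$. If the end is outer, then $\lambda_i^{-4}\vol D\to\infty$. We apply \eqref{sob} to a function which is $1$ on $D$ and is cut off in a fixed collar in the piece. Since $\|df\|_{L^2}=O(\lambda_i)$, we obtain $\vol D\to1$, so this case occurs at most once. The sets $D$ are disjoint, and therefore $m$ is bounded.
\end{proof}

\begin{theorem}\label{thm:nodal}
Every sequence in $\mathscr M(n,K)$ has a subsequence which converges to a nodal self-dual space. The components of this space are conformal to the non-trivial pieces of the subsequence.
\end{theorem}

\begin{proof}
Among all subsequences, choose one with the largest number of mutually separated sequences having non-trivial pieces. This number is not zero, since minimum points of $\rho$ give a piece without inner ends. By maximality, a sequence separated from the chosen ones has only trivial pieces, along any subsequence.

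Fix a small $\varepsilon>0$, truncate the chosen pieces far out along their ends, and remove them from $M_i$. For large $i$, every remaining point has a neighborhood of $d_i$-radius $1/\varepsilon$ which after rescaling is $\varepsilon$-close in $C^{10}$ to a part of a flat cone, with $|\log\rho-\log r|<\varepsilon$. Indeed, a sequence of exceptions would either subconverge to a point far out in an end, or give a further non-trivial piece.

By interpolation, the local functions $\log r$ are $C^5$-close to each other on overlaps. A partition of unity therefore gives a function $\tilde\rho$ without critical points, close to each local radial function and locally constant on the boundary. So each remaining component is a tube $\{a_i\le\tilde\rho\le a'_i\}$ with almost round cross-section $S^3/\Gamma$. It joins an outer end to an inner end, and $a'_i/a_i\to\infty$. We may assume that the pairing of the ends is independent of $i$.

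We next prove that the curvature decays toward the middle of a tube. Put $u=\log(\tilde\rho/a_i)\in[0,T]$, and let $\mathcal E(u,u')$ be the energy between two levels. On the universal cover of a level set, rescaled to unit size, the connections on $\Lambda_\pm$ have small curvature. By (A) it is bounded by $C\mathcal E(u-1,u+1)^{1/2}$, and in a Coulomb gauge \cite{Uh} the connection forms obey the same bound. So the Chern--Simons invariant of the level set corresponding to $\omega$, taken modulo $|\Gamma|^{-1}\mathbb Z$, has a small representative ${\rm cs}(u)$ with
$$
|{\rm cs}(u)|\le C\mathcal E(u-1,u+1).
$$
This representative is continuous in $u$. Hence the integral of $\omega$ between two levels is exactly ${\rm cs}(u')-{\rm cs}(u)$. The integral of $s^2$ below the level $u'$ is $O(e^{-4(T-u')})$.

Fix $u$, and put $\ell=\min(u,T-u)$ and $G(j)=\mathcal E(u-j,u+j)$. By \eqref{omega},
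$$
G(j-1)\le C\big(G(j+1)-G(j-1)\big)+Ce^{-4(\ell-j)},\qquad1\le j\le\ell-1.
$$
Thus $G(j-1)\le\frac C{C+1}G(j+1)+e^{-4(\ell-j)}$. Iterating this and using (A), we find $\eta\in(0,1/2)$, independent of $i$, such that
\begin{equation}\label{decay}
\rho^{2+k}|\nabla^k\Rm|\le C_ke^{-\eta\ell}.
\end{equation}

We now introduce coordinates. Follow the normal geodesics from the small boundary of the tube, and let $r$ be $a_i$ plus the arc length. In a flat cone, a small angle between a geodesic and the outward direction is about halved when the radius doubles. So for small $\varepsilon$ our geodesics remain almost radial, and $r/\tilde\rho$ remains close to $1$. Redefine $u=\log(r/a_i)$, and write $r^{-2}g_i=du^2+h_u$. If $(1+A)/r$ is the shape operator of the parallel hypersurfaces, then
\begin{equation}\label{riccati}
\partial_uh_u=2h_uA,\qquad\partial_uA+A+A^2=-r^2\Rm(\cdot,\partial_r)\partial_r.
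\end{equation}
The second equation keeps $A$ small, so there are no focal points. The hypersurfaces are transverse to the gradient of $\tilde\rho$. Hence they are graphs over a cross-section, and they move monotonically outward. We thus obtain coordinates for $0\le u\le T$, where now $T=\log(a'_i/2a_i)$.

By \eqref{decay} and \eqref{riccati}, $A=O(e^{-\eta\ell})$. The $k$-th tangential derivative of $A$ satisfies a linear equation with leading part $\partial_u+1+O(|A|)$, whose remaining terms are $O(e^{-\eta\ell})$ by induction. Since $\int|A|\,du$ is bounded, all derivatives of $A$ are $O(e^{-\eta\ell})$. The same then holds for $h_u-h_{T/2}$.

By the Gauss equation, the curvature of $h_{T/2}$ is $1+O(e^{-\eta T/2})$ with all derivatives. After diffeomorphisms, these metrics subconverge to a round metric $h$ on $S^3/\Gamma$. In the Bianchi gauge, the linearization of ${\rm Ric}=2h$ at this metric is invertible: up to a factor, it is $\nabla^*\nabla+2$ on trace-free tensors and $\nabla^*\nabla-4$ on the trace. So in this gauge $h_{T/2}-h=O(e^{-\eta T/2})$ in every $C^k$. Altogether,
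\begin{equation}\label{cyl}
|\nabla^k(r^{-2}g_i-g_0)|\le C_ke^{-\eta\ell}.
\end{equation}

Finally we extend the conformal factors $r^{-2}$ over the pieces, with uniform bounds at the scale of each piece. Along a subsequence, the complements of the necks converge smoothly, together with the coordinates on their collars. By \eqref{cyl}, the limit is a nodal self-dual space for any positive $\delta\le\eta/2$. Convergence on compact sets and \eqref{cyl} together give \eqref{conv}.
\end{proof}

\section{Limits of the twistor spaces}

We fix a nodal self-dual space $X$. Using the positive self-adjoint isomorphism between two inner products, we identify the twistor bundle of any metric on $X$ or $X(T)$ with that of $g_0$. This identification preserves $\sigma$.

We shall use the following form of Kodaira's stability theorem \cite{Ko}, combined with \cite{AHS}. It comes from the implicit function theorem, since $H^1(\mathscr O(1)^{\oplus2})=0$ and a non-zero real section of $\mathscr O(1)^{\oplus2}$ has no zero.

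\begin{enumerate}
\item[(C)] Suppose that the complex structure of a twistor space is slightly changed in the $C^\infty$ topology, and that $\sigma$ remains anti-holomorphic. Then over a relatively compact part of the base, the twistor lines deform to a fibration by real rational curves with normal bundle $\mathscr O(1)^{\oplus2}$. These are the only real holomorphic curves $C^1$-close to the original lines. The fibration and its self-dual structure depend continuously on the complex structure.
\end{enumerate}

This statement is local on the base. Since $X$ is asymptotic to a cylinder, it holds uniformly over all balls of a fixed size in $X$ and in the cylinder.

\subsection{The twistor space of a neck}
The twistor space of $\R\times S^3$ is the complement of two skew real lines in $\CP^3$. Projection to their product $Q=\CP^1\times\CP^1$ identifies it with the complement of the zero section in $N=\mathscr O(1,-1)$, the norm on $N$ being $e^{-u}$. The group ${\rm SO}(4)$ and $\sigma$ act on $N$, and each $\Gamma_e$ acts freely outside the zero section.

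Choose finitely many affine charts $q=(q_1,q_2)$ of $Q$ whose unit bidisks cover $Q$, with dual trivializations of $N$ and $N^{-1}$. We describe the first end of a pair by $N$ and the second by $N^{-1}$. Let $x$ and $y$ be the fiber coordinates, both multiplied by a large constant $\kappa$ which is fixed below. On a neck of length $T_e$ they are related by
\begin{equation}\label{tT}
xy=t_e,\qquad t_e=\kappa^2e^{-T_e}.
\end{equation}
Accordingly we consider the {\em nodal polydisks}
\begin{equation}\label{nodal}
\{(q,x,y)\in\C^4\set xy=t,\ |q_1|,|q_2|,|x|,|y|<r\}.
\end{equation}
For $p=(q,x,y)$ and $v\in\C^3$ we write
$$
p+v=(q_1+v_1,\ q_2+v_2,\ e^{v_3}x,\ e^{-v_3}y).
$$
This action preserves $xy$. On an ordinary polydisk in $\C^3$, $p+v$ has its usual meaning. Outside $x=y=0$ we measure distances and derivatives by the flat metric defined by this action. It is uniformly equivalent to the natural metric on the twistor space of the cylinder. Let $J_0$ be the standard complex structure.

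\begin{lemma}\label{lem:coord}
Let $1\le r<r'$ and $0<\eta<1$, and put $w=|x|^\eta+|y|^\eta$. Let $V^r$ be either the set \eqref{nodal} with $0<t<1/4$, or its punctured branch $\{x\ne0,\,y=0\}$ with $t=0$. Let $J$ be an integrable complex structure on $V^{r'}$ with $|\nabla^k(J-J_0)|\le\varepsilon_kw$ for all $k$. If $\varepsilon=\max_{k\le10}\varepsilon_k$ is small, there is a holomorphic embedding
$$
(V^r,J_0)\to(V^{r'},J),\qquad p\mapsto p+f(p),
$$
with $\|f\|_{C^1}\le C\varepsilon$. The constants are independent of $t$. On the punctured branch we can also require $\nabla^kf=O(|x|^{\eta/4})$ for all $k$.
\end{lemma}

\begin{proof}
If a function has bounded first and second derivatives, its Levi forms for $J$ and $J_0$ differ by $O(\varepsilon w)$. Hence the $J$-Levi form of the bounded function $\psi=|q|^2+w$ is at least $cw$ times the metric, with $c>0$.

Let $\phi$ run over $|q_1|^2,|q_2|^2,|x|^\eta,|y|^\eta$, and take $\theta>0$ small. If $\varepsilon\ll\theta$, the functions $\phi+\theta\psi$ are strictly $J$-plurisubharmonic. Suitable sublevel sets of them intersect in a domain $D$ with $V^{r_1}\subset D\subset V^{r_2}$, where $r<r_1<r_2<r'$. This domain is Stein for $J$. In the case of the punctured branch we use in addition that $\psi-\log|x|$ is strictly $J$-plurisubharmonic.

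We recall H\"ormander's theorem in the form given in \cite{De}. On a Stein manifold, suppose that a volume form $\mu$ has positive Ricci form $\Xi$. Then every $\ol\partial$-closed $(0,1)$-form $\alpha$ with $\int|\alpha|^2_\Xi\,\mu<\infty$ equals $\ol\partial h$ for some $h$ with $\int|h|^2\mu\le\int|\alpha|^2_\Xi\,\mu$.

The Ricci form of the flat volume form $dV$ with respect to $J$ is $O(\varepsilon w)$. So $\mu=e^{-\psi}dV$ has $\Xi\ge cw/2$. Let $z$ be one of $q_1,q_2,\log x$. Then $\alpha=\ol\partial_Jz$ is single-valued and $|\alpha|\le C\varepsilon w$. We obtain $h$ with $\ol\partial_J(z-h)=0$ and
$$
\int_D|h|^2dV\le C\varepsilon^2\int_Dw\,dV\le C\varepsilon^2.
$$
The last bound is independent of $t$, because $w$ decays exponentially toward the middle of the neck. Interior elliptic estimates on balls of a fixed size now give $\|h\|_{C^2}\le C\varepsilon$ on a set slightly larger than $V^r$.

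The three functions $z-h$ define a $J$-holomorphic map which is $C^1$-close to the identity on a convex set in the variables $(q,\log x)$, and which commutes with the period $2\pi\sqrt{-1}$. So it is injective and its image contains $V^r$. Its inverse is the required embedding.

On the punctured branch we take $\mu=|x|^{-\eta/2}e^{-\psi}dV$ instead. This changes $\Xi$ by $O(\varepsilon w)$, and $w|x|^{-\eta/2}$ is still integrable. The interior estimates then give the stated decay.
\end{proof}

\subsection{The limit space}
On the universal cover of an end of $X$, the twistor complex structure differs from $J_0$ by $O(e^{-2\delta u})$. We fix $\kappa$ so large that Lemma \ref{lem:coord} applies, with $\eta=2\delta$, $r=9$ and $r'=10$, to all our affine charts on all ends.

In the resulting holomorphic charts, the coordinate changes and the actions of $\Gamma_e$ and $\sigma$ extend over $x=0$ by Riemann's extension theorem. Since $f\to0$, they induce the standard maps on $Q$ and on the normal bundle $N$. Thus we can add a divisor $Q$ with normal bundle $N$ over the first end of a pair, and a divisor $Q$ with normal bundle $N^{-1}$ over the second. We identify these two divisors and divide by $\Gamma_e$. Doing this for all $e$, we obtain a compactification $Z_0$ of the twistor space of $X$, with a real structure.

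\begin{proposition}\label{prop:DF}
The conformal structure of $X$ extends to a compact self-dual orbifold $\ol X$, with one point added to each end. The space $Z_0$ is the Donaldson--Friedman space of $\ol X$. Namely, it is obtained from the twistor orbifold $\ol Z$ of $\ol X$ by blowing up the twistor lines over the added points and identifying the exceptional divisors in pairs.
\end{proposition}

\begin{proof}
We work on the universal cover of an end. By \cite{FN}, the divisor $Q$ can be blown down along the ruling on which its normal bundle has degree $-1$. The image is a real rational curve $L$ without real points and with normal bundle $\mathscr O(1)^{\oplus2}$. By \cite{AHS}, a neighborhood of $L$ is the twistor space of a self-dual 4-ball, on which $\Gamma_e$ acts.

The real lines near $L$ are given to first order by the real sections of the normal bundle of $L$. These sections are the twistor lines of the cylinder. The twistor lines of the end are also asymptotic to those of the cylinder. By the uniqueness in (C), the two families coincide near $L$. So the end is conformal to the punctured ball, and both assertions follow.
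\end{proof}

Corresponding charts of two paired ends form a chart of $Z_0$ defined on a nodal polydisk with $t=0$. We add finitely many ordinary polydisk charts, relatively compact in the twistor space of $X$. With each chart $\varphi$ we also include its conjugate $p\mapsto\sigma\varphi(\ol p)$. For $t\in\C^E$, let $U^r(t)$ be the disjoint union of all the polydisks of radius $r$, where a nodal polydisk belonging to $e$ has equation $xy=t_e$. We obtain a real orbifold atlas
$$
\varphi_0:U^8(0)\to Z_0,
$$
and we arrange that $\varphi_0(U^1(0))=Z_0$.

By a {\em transition}\, we mean a local change of charts in this atlas. At a double point we require it to be induced by the same element of $\Gamma_e$ on both branches. Since the two normal bundles are dual, it then has the form
\begin{equation}\label{trans}
(q,x,y)\mapsto(q',\lambda x,\lambda^{-1}y),
\end{equation}
where $q'$ and $\lambda\ne0$ are holomorphic on the nodal polydisk near that point. The germs of transitions with source and target in a given compact set form a compact set.

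\subsection{Convergence of the charts}
Let $W_T$ be the twistor bundle of $(X(T),g_T)$, with its almost complex structure $J_T$. Let $t$ be given by \eqref{tT}. We define $\varphi_T:U^8(t)\to W_T$ as follows. On ordinary polydisks it is $\varphi_0$. Suppose that the branches of a nodal chart are $p\mapsto p+f^+(q,x)$ and $p\mapsto p+f^-(q,y)$ in the coordinates of the cylinder. Then we put
$$
\varphi_T(p)=p+\chi f^+(q,x)+(1-\chi)f^-(q,y).
$$
The maps $\varphi_T$ are injective on balls of a fixed size. They and their local inverses have bounded derivatives of every order, uniformly in $T$.

\begin{proposition}\label{prop:charts}
Suppose that $(M_i,[g_i])$ converges to $X$, and let $Z_i$ be the twistor spaces. For large $i$ there are real holomorphic maps $\varphi_i:U^6(t_i)\to Z_i$ of the form $\varphi_i(p)=\varphi_{T_i}(p+f_i(p))$, with $\|f_i\|_{C^1}\to0$.
\end{proposition}

\begin{proof}
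The tensor $\varphi_T^*J_T-J_0$ is supported near the middle of the necks, where it is $O(e^{-\delta\ell/2})$ with all derivatives. By \eqref{conv}, the complex structure of $Z_i$ differs from $J_{T_i}$ by $o(1)e^{-\delta\ell}$. So Lemma \ref{lem:coord} applies to its pull-back, with $\eta=\delta/4$ and $\varepsilon\to0$. On ordinary polydisks the same proof works with $w=1$ and $\psi=|z|^2$. We apply this to one chart in each conjugate pair, and define the other by conjugation.
\end{proof}

\section{A family containing all nearby twistor spaces}

\subsection{Functions on boxes}
A {\em box}\, in $U^8(0)$ is a product of three factors, each of which is a bounded convex open set in $\C$, with the following modification in a nodal polydisk. There the third factor is either such a set with closure in one punctured branch, or a set $\{xy=0,\ |x|,|y|<r\}$. In the latter case we call the box nodal. A box $P$ determines an open set $P(t)\subset U^8(t)$ for small $t$, by using the same coordinates or, in the nodal case, the same inequalities.

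Let $H(P)$ be the Banach space of bounded holomorphic maps $P\to\C^3$. We also regard them as vector fields, by means of the action $p+v$. On a nodal polydisk this means that we use the frame $\partial_{q_1},\partial_{q_2},x\partial_x-y\partial_y$. A function on a nodal box is uniquely written as
\begin{equation}\label{laurent}
f_0(q)+xf_+(q,x)+yf_-(q,y).
\end{equation}
By Laurent expansion, the same formula describes the holomorphic functions on $P(t)$. So for all boxes we have an identification $H(P)\simeq H(P(t))$, and the norms are uniformly equivalent for small $t$.

The terms of \eqref{laurent} are given by Cauchy integrals over circles with $|x|$ or $|y|$ near $r$. Hence a uniformly bounded family of functions on $P(t)$, whose values on those circles are holomorphic in $t$ and in further parameters, is a holomorphic map into $H(P)$. In particular, composition is holomorphic in $t$ and in both maps, as long as the image of the inner map stays relatively compact in the domain of the outer one.

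A {\em product covering}\, $\{P_j\}$ of a box is obtained by covering the closure of each factor by finitely many disks, intersecting them with the factor, and taking products. For a nodal factor we use one smaller nodal factor, and disks whose closures miss the node. There are arbitrarily fine product coverings. We need the following classical bounded solution of the Cousin problem.

\begin{lemma}\label{lem:cousin}
For a product covering of $P$ there is a bounded linear map $R:\bigoplus H(P_j)\to H(P)$ which is a left inverse of the restriction. Moreover, for $f=(f_j)$, the family $(f_j-Rf)$ is the image of $(f_k-f_l)$ under a bounded linear map $\bigoplus H(P_k\cap P_l)\to\bigoplus H(P_j)$.
\end{lemma}

\begin{proof}
First consider one factor. Let $\{\chi_k\}$ be a smooth partition of unity subordinate to the covering of its closure. Let $\mathcal C$ be the Cauchy transform, which solves the $\ol\partial$-equation and is bounded in the supremum norm. On a nodal factor we apply it on each branch and subtract the value at the node. Put
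$$
Rf=\sum_k\chi_kf_k-\mathcal C\Big(\sum_kf_k\ol\partial\chi_k\Big).
$$
This is a left inverse of the restriction. For arbitrary $f_{kl}\in H(P_k\cap P_l)$, put
$$
a_j=\sum_k\chi_kf_{jk}+\mathcal C\Big(\sum_{k,l}\chi_lf_{kl}\ol\partial\chi_k\Big)\quad\text{on }P_j.
$$
Both $a_j$ and $\ol\partial a_j$ are bounded, so $(f_{kl})\mapsto(a_j-\mathcal C\ol\partial a_j)$ is a bounded linear map to $\bigoplus H(P_j)$. If $f_{kl}=f_k-f_l$, then $a_j=f_j-Rf$, as required.

For three factors, let $R_m$ be this operator in the $m$-th variable, and let $\iota_m$ be the corresponding restriction. Put $R=R_1R_2R_3$ and $e_m=\iota_mR_m$. The second assertion follows from
$$
1-e_1e_2e_3=(1-e_1)+e_1(1-e_2)+e_1e_2(1-e_3).\qedhere
$$
\end{proof}

\subsection{The base of the family}
We choose a finite real collection $\mathcal A$ of transitions. Each $\gamma\in\mathcal A$ is defined near the closure of a box $P_\gamma\subset U^4(0)$ and maps this closure into $U^4(0)$. By compactness we can require the following.

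\begin{enumerate}
\item[(a)] For each polydisk of $U^4(0)$, certain members of $\mathcal A$, called {\em principal}, have boxes forming a product covering of that polydisk. They map the closures of their boxes into $U^2(0)$.
\item[(b)] Every germ of a transition with source in $U^4(0)$ and target in $U^3(0)$ is a germ of a member of $\mathcal A$.
\end{enumerate}

Each $\gamma$ extends to a map $\gamma_t$ on $P_\gamma(t)$. For a box which is not nodal we use the same coordinate expression. For a nodal box we extend $q'$ and $\lambda$ in \eqref{trans} by \eqref{laurent}. Put
$$
C^0=H(U^4(0)),\qquad C^1=\bigoplus_{\gamma\in\mathcal A}H(P_\gamma).
$$
For small $(t,v)\in\C^E\times C^1$ we define the deformed transitions by
$$
\gamma_{t,v}(p)=\gamma_t(p)+(d\gamma\cdot v_\gamma)(p),\qquad p\in P_\gamma(t).
$$
Here $d\gamma$ is the matrix of the differential in the above frames. The product is formed at $t=0$ and then extended.

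A {\em relation}\, consists of $\alpha,\beta,\gamma\in\mathcal A$ and a box $P\subset P_\beta\cap P_\gamma$, such that $\gamma(\ol P)\subset P_\alpha$ and $\alpha\gamma=\beta$ on $P$. It determines a holomorphic germ $F:(\C^E\times C^1,0)\to(H(P),0)$ by
$$
\alpha_{t,v}\circ\gamma_{t,v}=\beta_{t,v}+d\beta\cdot F(t,v).
$$
The derivative of $F$ with respect to $v$ at the origin is
\begin{equation}\label{DF}
DF(v)=v_\gamma-v_\beta+\gamma^*v_\alpha.
\end{equation}
We also define $\partial:C^0\to C^1$ by $(\partial h)_\gamma=h-\gamma^*h$.

\begin{lemma}\label{lem:finite}
The operator $\partial$ has finite-dimensional kernel. Its image is closed and has a closed real complement $S$. There are finitely many relations whose common zeros in $\C^E\times S$ lie, near the origin, in a finite-dimensional complex submanifold.
\end{lemma}

\begin{proof}
Let $\iota:C^0\to C^1$ be the restriction, and let $R:C^1\to C^0$ be the map of Lemma \ref{lem:cousin} applied to the principal components. By Montel's theorem, $\partial-\iota$ is compact. So $R\partial$ is the identity plus a compact operator. Hence $\partial$ has finite-dimensional kernel and closed complemented image. Averaging a projection with its conjugate makes the complement real.

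Take $\gamma\in\mathcal A$, a principal $\beta$, and a point $p$ in the closure of $P_\beta\cap P_\gamma$. The germ $\beta\gamma^{-1}$ at $\gamma(p)$ has source in $U^4(0)$ and target in $U^2(0)$. By (b) it is a germ of some $\alpha\in\mathcal A$. So every member of a sufficiently fine product covering of $P_\beta\cap P_\gamma$ is the box of a relation. Let $\mathbf F$ be the direct sum of the maps $F$ for these finitely many relations.

The last term of \eqref{DF} is a compact operator, again by Montel's theorem. By the first assertion of Lemma \ref{lem:cousin}, the map
$$
v\mapsto(v_\gamma-v_\beta)|_{P_\beta\cap P_\gamma}
$$
therefore factors through $D\mathbf F$, up to a compact operator. Now on $P_\beta\cap P_\gamma$ we have
$$
v_\gamma-Rv=(v_\gamma-v_\beta)+(v_\beta-Rv).
$$
By Lemma \ref{lem:cousin}, the last term is a bounded linear function of the differences of principal components. For fixed $\gamma$ the sets $P_\beta\cap P_\gamma$ form a product covering of $P_\gamma$. So we may apply the lemma once more, and find a bounded operator $L$ such that
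$$
1-\iota R-L\,D\mathbf F\quad\text{is compact on }C^1.
$$

Let $\Pi$ be the projection onto $S$ along $\partial C^0$. Then $\Pi\iota=\Pi(\iota-\partial)$ is compact. Hence the derivative with respect to $v$ of the holomorphic map $\Pi L\mathbf F:\C^E\times S\to S$ is the identity plus a compact operator. By the implicit function theorem, its zeros lie in a finite-dimensional submanifold.
\end{proof}

Let $(\mathscr B,0)\subset\C^E\times S$ be the germ defined by {\em all}\, relations. By the lemma it is a finite-dimensional complex analytic germ. Since the local ring of the submanifold is Noetherian, finitely many relations already define it. It has a real structure and real holomorphic functions $t_e$. We use the reduced structure, except in the proof of Theorem \ref{thm:smooth}.

\subsection{The total space}
Put $\mathscr U=\{(p,b)\set b\in\mathscr B,\ p\in U^3(t(b))\}$. By (b), each germ of a transition within $U^3(0)$ gives a germ of an automorphism of $\mathscr U$ over $\mathscr B$, namely $(p,b)\mapsto(\gamma_b(p),b)$. The relations with $\alpha=\beta=\gamma$ show that an identity germ gives the identity. The relations in which $\alpha$ is an identity then show that the automorphism does not depend on the chosen member of $\mathcal A$. The remaining ones show that compositions are preserved.

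Thus we have a cocycle, and we glue in the usual way, using the polydisks of radius $2$. The germs involved lie in a compact set, so the required identities hold over one neighborhood of $0$ in $\mathscr B$. Since $U^1(0)$ covers $Z_0$, after shrinking $\mathscr B$ we obtain a proper holomorphic map
\begin{equation}\label{family}
\pi:\mathscr Z\to\mathscr B,\qquad\pi^{-1}(0)=Z_0,
\end{equation}
with a real structure.

Near a smooth point of $Z_0$ outside the double locus, $\pi$ is a product. Near a double point it is the quotient of $\{xy=t_e(b)\}\subset\C^4\times\mathscr B$ by a subgroup of $\Gamma_e$. In particular it is flat. Since $\Gamma_e$ acts freely outside the zero section of $N$, a non-trivial element fixing a double point has $\lambda\ne1$ there, in the notation of \eqref{trans}. So its fixed points in $\mathscr U$ lie in $x=y=0$. Hence the fiber $\mathscr Z_b$ is a manifold whenever all $t_e(b)\ne0$.

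Put
$$
\mathscr B_+=\{b\in\mathscr B\set b\text{ is real and }t_e(b)>0\text{ for all }e\},
$$
and define $T(b)$ for $b\in\mathscr B_+$ by \eqref{tT}. The main result of this section is the following.

\begin{theorem}\label{thm:family}
For any nodal self-dual space $X$, the family \eqref{family} has the following properties if $\mathscr B$ is sufficiently small.

(i) For $b\in\mathscr B_+$, the fiber $\mathscr Z_b$ is the twistor space of a self-dual metric $g_b$ on $X(T(b))$. These conformal structures form a continuous family, and $\|g_b-g_{T(b)}\|_{k,0}\to0$ for every $k$ as $b\to0$.

(ii) If $(M_i,[g_i])$ converges to $X$, there are points $b_i\to0$ of $\mathscr B_+$ such that $[g_i]$ is isomorphic to $[g_{b_i}]$ for all large $i$. In particular $Z_i\simeq\mathscr Z_{b_i}$, preserving the real structures.
\end{theorem}

\begin{proof}
Choose slightly larger boxes $P'_\gamma\supset\ol P_\gamma$ in $U^5(0)$, whose closures are still mapped by $\gamma$ into $U^4(0)$. We first note that
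\begin{equation}\label{almost}
\sup_{P'_\gamma(t)}{\rm dist}(\varphi_T\circ\gamma_t,\varphi_T)\to0\qquad\text{as all }T_e\to\infty.
\end{equation}
Indeed, outside a set $\{|x|,|y|<\theta\}$ both maps converge to $\varphi_0$. Inside it, $\varphi_T$ and $\gamma_t$ differ from a chart and a transition of the cylinder by amounts which tend to zero with $\theta$, uniformly in $T$. For the cylinder the two maps agree exactly.

Let $b\in\mathscr B_+$ tend to $0$, and put $T=T(b)$. By \eqref{almost}, the local maps from $\mathscr Z_b$ to $W_T$ defined by $\varphi_T$ agree on overlaps up to a uniformly small error. Their derivatives are uniformly bounded, so the error is small in every $C^k$ by interpolation. We patch them by taking the center of mass with respect to a real partition of unity with uniformly bounded derivatives. The result is a $\sigma$-equivariant local diffeomorphism
$$
\Phi_b:\mathscr Z_b\to W_T.
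$$
It is a covering, since $\mathscr Z_b$ is compact. It converges to the identity outside the double locus, so a fixed point over the compact part of $X$ has just one preimage. Hence it is a diffeomorphism.

Under $\Phi_b$, the complex structure of $\mathscr Z_b$ differs from $J_T$ by $o(1)$, uniformly in every $C^k$. Over each ball of a fixed size, $J_T$ in turn differs by $o(1)$ from the twistor complex structure of a ball in $X$ or in the cylinder. So (C) applies over all these balls, and by its uniqueness statement the local fibrations agree on overlaps. Thus $\mathscr Z_b$ is a twistor space, and its conformal structure has a representative $g_b$ with the stated estimate. Near a point of $\mathscr B_+$ the map $\pi$ is a family of compact manifolds, and continuity follows from (C) again. This proves (i).

For (ii), take the maps $\varphi_i$ of Proposition \ref{prop:charts}. They are invertible on balls of a fixed size, with uniform bounds. So by \eqref{almost} there are unique small elements $v_i\in\bigoplus H(P'_\gamma)$ such that
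$$
\varphi_i\circ\gamma_{t_i,v_i}=\varphi_i\quad\text{on }P'_\gamma(t_i).
$$
They are real and tend to zero.

It remains to move $v_i$ into $S$. For small $h\in C^0$, let $\tau_h(p)=p+h(p)$. Given $r<4$, this map has a local inverse over $U^r(t)$ when $h$ is small, uniformly in $t$: the equation $k+h(p+k)=0$ is solved by contraction, using Cauchy's estimate. For small $v\in\bigoplus H(P'_\gamma)$ we can therefore define $h*v\in C^1$ by
$$
\gamma_{t,h*v}=\tau_h^{-1}\circ\gamma_{t,v}\circ\tau_h\quad\text{on }P_\gamma(t).
$$
As $v$ is given on the larger boxes, $h*v$ is holomorphic in $(t,v,h)$. Its derivative with respect to $h$ at the origin is $\partial$. By Lemma \ref{lem:finite} and the implicit function theorem, there is a real holomorphic germ $h(t,v)$, vanishing at the origin, with $h(t,v)*v\in S$.

Put $h_i=h(t_i,v_i)$ and $b_i=(t_i,h_i*v_i)$. Then $b_i$ is real and tends to $0$. The maps $\gamma_{b_i}$ are changes of charts for $\varphi_i\circ\tau_{h_i}$. So, for large $i$, the two sides of a given relation are uniformly close and have the same image in $Z_i$. Hence they are equal. As $\mathscr B$ is defined by finitely many relations, $b_i\in\mathscr B_+$ for large $i$.

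The maps $\varphi_i\circ\tau_{h_i}$ now define a real holomorphic map $\mathscr Z_{b_i}\to Z_i$. It is uniformly $C^1$-close to $\Phi_{b_i}$, so it is a covering of degree one, and thus biholomorphic. By the uniqueness in (C) it preserves the twistor lines. This proves (ii).
\end{proof}

\subsection{The unobstructed case}
When the usual obstruction space vanishes, we can describe the base completely.

\begin{theorem}\label{thm:smooth}
Suppose that $H^2(\ol Z,\Theta_{\ol Z})=0$, where $\Theta_{\ol Z}$ is the orbifold tangent sheaf. Then $\mathscr B$ is smooth and $t:\mathscr B\to\C^E$ is a submersion at $0$. Hence $\mathscr B_+$ can be taken to be a product of a ball and $(0,\varepsilon)^E$, and all self-dual structures sufficiently near $X$ in the sense of \eqref{conv} are deformations of each other.
\end{theorem}

\begin{proof}
Let $\Theta_0$ be the sheaf on $Z_0$ of invariant vector fields spanned by the frames of Section 4.1. We recall the computation of \cite{DF}. This sheaf is the kernel of the difference map from the logarithmic tangent sheaf of the normalization onto a bundle on the double locus. That bundle is an extension of $\Theta_Q$ by $\mathscr O_Q$, so it has $H^1=H^2=0$. The logarithmic tangent sheaf has the same cohomology as the sheaf of vector fields on $\ol Z$ tangent to the blown-up lines. The normal bundles of these lines also have $H^1=H^2=0$. Hence $H^2(\Theta_0)\simeq H^2(\Theta_{\ol Z})=0$.

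Give $\mathscr B$ the possibly non-reduced structure defined by the relations. A Zariski tangent vector $(0,v)$ is annihilated by all the maps \eqref{DF}. So it defines a cocycle on $U^3(0)$, and a class in $H^1(\Theta_0)$. Suppose that this class is zero, so that $v=\partial h$ there for a vector field $h$ on $U^3(0)$. The formula $h=v_\beta+\beta^*h$ on the principal boxes extends $h$ to an element of $C^0$. By the linearized relations this extension is well defined, and $v=\partial h$ in $C^1$. Since $v\in S$, we get $v=0$. Thus
$$
\dim T_0\mathscr B\le|E|+\dim H^1(\Theta_0).
$$

Let $z$ be linear coordinates on $H^1(\Theta_0)$. Since $H^2(\Theta_0)=0$ and the polydisks are Stein, the transitions of $U^6(0)$ lift order by order to a cocycle for $U^6(t)$ over $\C[[t,z]]$. We choose it so that its first-order class at $t=0$ is $z$. Its coefficients are bounded on the boxes $P'_\gamma$. Applying $h(t,v)$ formally, we obtain a formal map $\C^E\times H^1(\Theta_0)\to\mathscr B$ over $\C^E$, which is injective on tangent spaces.

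So the completed local ring of $\mathscr B$ surjects onto $\C[[t,z]]$. By the bound on the tangent space, this surjection is an isomorphism. The last assertion follows from Theorem \ref{thm:family}.
\end{proof}

\section{Boundedness of twistor spaces}

We call two self-dual manifolds {\em deformation equivalent}\, if, up to oriented diffeomorphism, they are joined by a continuous path of self-dual conformal structures. From now on we take $\mathscr B$ to be the intersection of a representative of the germ with a small ball. Then $\mathscr B_+$ is a relatively compact semianalytic set. Such a set has finitely many components. Each is path connected, and each point in its closure is reached from it by a real analytic arc \cite{BM}.

\begin{theorem}\label{thm:main}
Let $(M_i,[g_i])$ be any sequence in $\mathscr M(n,K)$. After passing to a subsequence, there is a proper flat holomorphic family $\mathscr Z\to(\mathscr B,0)$ with a real structure, over a finite-dimensional base, with the following properties.

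(i) The twistor space of $(M_i,[g_i])$ is the fiber over a real point $b_i$, and $b_i\to0$.

(ii) The central fiber is the Donaldson--Friedman space of the conformal compactifications of the non-trivial pieces of the sequence.

(iii) There is a real holomorphic map from a disk $\{|\zeta|<\varepsilon\}$ to $(\mathscr B,0)$ such that the fibers over $\zeta>0$ are twistor spaces of manifolds deformation equivalent to all the $(M_i,[g_i])$. Near the double locus, the family over the disk is a finite quotient of $xy=\zeta^{m_e}$, with positive integers $m_e$.
\end{theorem}

\begin{proof}
The first two assertions follow from Theorem \ref{thm:nodal}, Proposition \ref{prop:DF} and Theorem \ref{thm:family}. We may assume that all $b_i$ lie in one component of $\mathscr B_+$. Choose a real analytic arc in this component which tends to $0$, and complexify it. Then $t_e$ is $\zeta^{m_e}$ times a unit, and the unit can be absorbed in $x$.
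\end{proof}

\begin{theorem}\label{thm:bdd}
For any $n$ and $K$ there are finitely many families \eqref{family} such that every member of $\mathscr M(n,K)$ is isomorphic to some $[g_b]$, $b\in\mathscr B_+$, in one of them. In particular $\mathscr M(n,K)$ meets only finitely many deformation classes.
\end{theorem}

\begin{proof}
Up to diffeomorphism there are countably many manifolds $X$ with identifications of their ends. In Theorem \ref{thm:nodal} we may take $\delta$ rational. Fix $X$ and $\delta$. The metrics $g$ which make $X$ a nodal self-dual space form a separable metrizable space for the norms $\|\cdot\|_{k,\delta}$, because $g-g_0$ is a limit of compactly supported tensors.

For each $g$ choose a family as in Theorem \ref{thm:family}. By (ii) of that theorem, there is a $k$ such that the family contains every self-dual metric $g'$ on $X(T)$ with all $T_e\ge k$ and $\|g'-g_T\|_{k,\delta}<1/k$. The map $g\mapsto g_T$ is continuous, uniformly in $T$. Hence $g$ has a neighborhood such that any sequence converging to a member of this neighborhood eventually lies in the family of $g$.

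Countably many of these neighborhoods cover all possibilities. We thus obtain a countable list of families such that every sequence in $\mathscr M(n,K)$ has a subsequence contained in one of them. If finitely many did not suffice, we could choose the $i$-th term of a sequence outside the first $i$ families. This is a contradiction. The last assertion follows since each $\mathscr B_+$ has finitely many path components.
\end{proof}

To keep the deformations within the metrics of positive scalar curvature, we need the continuity of the Yamabe constant at a nodal space. This is a version of Kobayashi's argument for connected sums \cite{Kob}. Put $I_g(f)=\int(6|df|^2+sf^2)$, and let $Y(X)$ be the infimum of $I_g(f)/\|f\|_{L^4}^2$ over compactly supported functions on $X$.

\begin{lemma}\label{lem:Y}
Let $g'_i$ be metrics on $X(T_i)$, with all $T_{i,e}\to\infty$ and $\|g'_i-g_{T_i}\|_{2,0}\to0$. Then $\limsup Y([g'_i])\le Y(X)$. If $Y(X)>0$, then $Y([g'_i])\to Y(X)$.
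\end{lemma}

\begin{proof}
The first assertion follows by transplanting test functions. Suppose $Y(X)>0$. Since $s\to6$ on the ends, and the $L^4$-norm controls the $L^2$-norm on a compact set, we have $\|f\|_{H^1}^2\le CI_g(f)$ on $X$.

Let $f$ be a function on $X(T_i)$. In the middle third of each neck, some segment of length one carries a fraction $O(1/T_{i,e})$ of both $\|f\|_{H^1}^2$ and $\|f\|_{L^4}^4$. Cutting $f$ off in these segments gives a compactly supported function $\tilde f$ on $X$. Uniformly in $f$, we have $\|\tilde f\|_{L^4}=(1+o(1))\|f\|_{L^4}$ and
$$
I_{g'_i}(f)=I_g(\tilde f)+o(1)\|\tilde f\|_{H^1}^2=(1+o(1))I_g(\tilde f).
$$
Hence $\liminf Y([g'_i])\ge Y(X)$.
\end{proof}

\begin{theorem}\label{thm:Y}
Let $n\ge0$ and $c>c'>0$. There is a finite list of compact self-dual manifolds with the following property. Every compact connected self-dual manifold with $b_1+b_2\le n$ and Yamabe constant at least $c$ can be deformed to a member of the list, through self-dual structures with Yamabe constant greater than $c'$.
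\end{theorem}

\begin{proof}
These manifolds lie in some $\mathscr M(n,K)$. By Lemma \ref{lem:Y}, their nodal limits satisfy $Y(X)\ge c$. For such an $X$, the same lemma and Theorem \ref{thm:family} (i) allow us to shrink $\mathscr B$ so that $Y([g_b])>c'$ on $\mathscr B_+$. We repeat the proof of Theorem \ref{thm:bdd} with these families, and choose one point in each component of each $\mathscr B_+$.
\end{proof}

\section{Discussions about the non-collapsing condition}

As explained in \cite[Section 5]{Ho}, one sequence of LeBrun metrics can have several limits, depending on the base point and the scale. For a non-collapsing sequence, the central fiber in Theorem \ref{thm:main} contains the twistor spaces of all the non-trivial pieces at once. The functions $t_e$ record the ratios of the scales.

If $b_1=0$ and $b_2\le3$, a self-dual manifold with $Y>0$ has $2\chi+3\tau=4-b_2>0$, and then $Y$ has a uniform positive lower bound \cite[Proposition 3.2]{TV2}. So in this range our theorems cover every degeneration of positive scalar curvature. In general, positivity alone is not enough for finiteness. The conformally flat manifolds $S^1\times S^3/\mathbb Z_m$ have $Y>0$ and bounded Betti numbers, but they have distinct fundamental groups.

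We have not treated collapsing sequences, and our proof gives no explicit bound on the number of deformation classes. In particular we do not decide whether every self-dual metric of positive scalar curvature on $n\CP^2$ is a deformation of a LeBrun metric. Theorem \ref{thm:Y} shows that if this moduli space has infinitely many path components, then the suprema of the Yamabe constant on them must tend to zero.

\end{document}
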